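\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}

\begin{document}

\title[Dynamical Mordell--Lang when $\lambda_1>\lambda_2$]{Dynamical Mordell--Lang for rational maps with dominant first dynamical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
With a bootstrap argument for heights resembling one used by Baladi, Carrand and Demers for Sinai billiards, and building on work of Matsuzawa--Wang and Xie, we prove the dynamical Mordell--Lang conjecture for all Zariski dense orbits of rational maps with $\lambda_1>\lambda_2$, in every dimension and characteristic. On surfaces this gives the full conjecture for such maps, in particular for all birational maps with $\lambda_1>1$. For the same class, we obtain the Kawaguchi--Silverman conjecture and, on projective space, Silverman's conjecture on the positivity of the canonical height.
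\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Background}
Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of an irreducible projective variety of dimension $d\ge2$ over an algebraically closed field $\kk$. Write $X_f$ for the set of points of $X(\kk)$ whose forward orbit avoids the indeterminacy locus of $f$. The \emph{return set} of $x\in X_f$ to a closed set $Z$ is $\{n\ge0: f^n(x)\in Z\}$. The dynamical Mordell--Lang conjecture (DML) \cite{GT,BGT3} predicts that, in characteristic zero, every return set is a finite union of arithmetic progressions, a single integer counting as a progression. For a Zariski dense orbit, this says that the orbit is \emph{generic}: it meets every proper closed subset in finitely many points.

\smallskip
The conjecture generalises the Skolem--Mahler--Lech theorem on linear recurrences. Bell, Ghioca and Tucker \cite{BGT1} proved it for \'etale maps by $p$-adic interpolation. Xie proved it for birational morphisms of the affine plane and some other birational surface maps \cite{X1}, and then for all polynomial maps of the affine plane over $\overline\QQ$ \cite{X2}. More recently, Xie and Yang \cite{XY} treated further classes of endomorphisms by comparing growth rates of heights. For a general rational map, it is known that a return set is a finite union of progressions together with a set of density zero \cite{BGT2}. In positive characteristic DML is false, already for linear maps.

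\smallskip
Two other conjectures concern the heights along a dense orbit over $\overline\QQ$. Kawaguchi and Silverman \cite{Sil,KS} expect them to grow at the exponential rate $\lambda_1$, the first dynamical degree of $f$. On projective space, Silverman \cite{Sil} expects moreover that the canonical height is positive if $\lambda_1>1$.

For maps with $\lambda_1>\lambda_2$, called $1$-cohomologically hyperbolic, Matsuzawa and Wang \cite{MW} proved the Kawaguchi--Silverman conjecture for \emph{generic} orbits. They use a recursive inequality between heights which holds only outside a base locus, so the conjecture itself remained conditional on DML; see the discussion in the introduction of \cite{X3}. On surfaces, Xie \cite{X3} bypassed DML by showing that visits to the base locus, having density zero, do not affect the growth rate. This does not show that the visits stop. Canonical heights were constructed for regular affine automorphisms \cite{Ka}, for plane polynomial maps with $\lambda_1>\lambda_2$ \cite{JW}, and for birational surface maps \cite{JR}.

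\smallskip
We show here that the visits do stop, in every dimension, and we settle the three conjectures for dense orbits when $\lambda_1>\lambda_2$. To our knowledge, DML was open even for birational maps of $\PP^2$ with $\lambda_1>1$.

\smallskip
The scheme of the proof resembles that of Baladi, Carrand and Demers \cite{BCD}, who adapted theirs from \cite{BD}. They need the curves cut short by the singularities of a billiard to carry a small share of a weighted sum. The singular contribution has a smaller exponential rate than the total, so a lower bound on the total makes it negligible. Starting from a well chosen pivot, a convexity inequality carries the lower bound past the supremum of the parameters where it was known. We use no result of \cite{BCD}, but we run a similar bootstrap with time as the parameter. Heights correspond to the weighted sums, subvarieties to the singularities, and $\lambda_2<\lambda_1$ to the pressure gap.

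\subsection{Results}
Fix an embedding $X\subset\PP^N$, let $L$ be the hyperplane bundle, and put $L_m=(f^m)^*L$. Intersection numbers of the $L_m$ are computed on any normal birational model on which the iterates concerned are morphisms. Set
$$
\delta_i(m)=(L_m^i\cdot L_0^{d-i})\,,\qquad \lambda_i=\lim_{m\to\infty}\delta_i(m)^{1/m}\ge1\,.
$$
The limits exist and form a log-concave sequence \cite{DS,Da,Tr}. Throughout, we assume
\begin{equation}\label{gap}
\lambda_1>\lambda_2\,.
\end{equation}
On a surface, $\lambda_2$ is the degree of the field extension defined by $f$, so \eqref{gap} holds for all birational maps with $\lambda_1>1$. Monomial maps given by Pisot matrices provide examples in every dimension.

\begin{theorem}\label{main}
Assume \eqref{gap}, with $\kk$ of any characteristic. There is a closed set $E\subsetneq X$ such that the following are equivalent for $x\in X_f$:
\begin{enumerate}
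\item[(a)] the orbit of $x$ is infinite and is not eventually contained in $E$;
\item[(b)] the orbit of $x$ is Zariski dense;
\item[(c)] the orbit of $x$ is infinite and meets every closed set $Z\subsetneq X$ in finitely many points.
\end{enumerate}
\end{theorem}

\begin{cor}\label{surf}
If $X$ is a surface and \eqref{gap} holds, then every return set of every $x\in X_f$ is a finite union of arithmetic progressions.
\end{cor}

Next, let $K\subset\kk$ be a finitely generated field of definition for $X\subset\PP^N$ and $f$, and let $h\ge1$ be a height attached to $L$ (see \S\ref{basic}).

\begin{theorem}\label{heights}
Assume \eqref{gap}.
\begin{enumerate}
\item[(a)] For every closed set $Z\subsetneq X$ defined over $\overline K$, there is $C$ such that $f^n(x)\notin Z$ whenever $x\in X_f(K)$ has a dense orbit and $n\ge C(1+\log h(x))$.
\item[(b)] If $x\in X_f(K)$ has a dense orbit, then $h(f^{n+1}(x))/h(f^n(x))\to\lambda_1$.
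\item[(c)] If the orbit of $x\in X_f(K)$ is not dense, then $\limsup h(f^n(x))^{1/n}\le\lambda_2$.
\end{enumerate}
\end{theorem}

Part (b) implies the Kawaguchi--Silverman conjecture for $f$. Part (c) is close to bounds in \cite{JW,MW}, and is included because the next statement uses it.

\begin{theorem}\label{canon}
Assume \eqref{gap}, with $X=\PP^d$ and $\kk=\overline\QQ$. For every $x\in X_f$, the limit
$$
\hat h(x)=\lim_{n\to\infty}\lambda_1^{-n}h(f^n(x))
$$
exists and is finite. It is positive if and only if the orbit of $x$ is Zariski dense.
\end{theorem}

Since $\delta_1(n)\asymp\lambda_1^n$ under \eqref{gap} by \cite{DF}, the function $\hat h$ is the canonical height of \cite{Sil}.

When $d\ge3$, we do not obtain DML for orbits trapped in $E$, because the restriction of $f$ to an invariant subvariety need not satisfy \eqref{gap}. We prove nothing when $\lambda_2\ge\lambda_1$, which is the case of endomorphisms of $\PP^d$.

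\medskip
Here is the plan. Section~\ref{basic} fixes notation and gives two basic lemmas, on heights along a subvariety and on the frequency of returns.

Section~\ref{prep} contains the two estimates that the bootstrap plays against each other. Lemma~\ref{siu} predicts the next height of an orbit, provided that the current point lies outside a closed set $B$. The first key lemma, Lemma~\ref{key1}, says that heights grow at a rate at most $\lambda_2$ along an orbit segment \emph{ending} in a given proper closed set. Unlike Lemma~\ref{siu}, it has no exceptional set, and this is what allows the argument to close.

In \S\ref{boot} we find a pivot, that is, one sufficiently long stretch of growth faster than $\lambda_2$. The second key lemma, Lemma~\ref{key2}, shows that this stretch never ends: fast growth keeps the orbit out of $B$, and staying out of $B$ prolongs fast growth. Theorems~\ref{main} and~\ref{heights} follow. Theorem~\ref{canon} needs a version of Lemma~\ref{siu} with explicit errors, which is proved in \S\ref{sec:canon}.

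\section{Notation. Cone Lemma. Density Lemma}\label{basic}

Let $U_m$ be the open set of points $y$ such that $y,f(y),\dots,f^{m-1}(y)$ avoid the indeterminacy locus. Put $q_m=\delta_1(m+1)/\delta_1(m)$. By the definition of $\lambda_1$, by \eqref{gap}, and by log-concavity,
\begin{equation}\label{degs}
\liminf q_m\le\lambda_1\le\limsup q_m\,,\qquad \delta_i(m)=o(\delta_1(m))\quad(2\le i\le d)\,.
\end{equation}

Every finitely generated field $K$ carries a height machine; see \cite{La} for number fields and positive characteristic, and \cite{Mo} in characteristic zero. It attaches to each line bundle $M$ on a projective variety $Y$ over $\overline K$ a function $h_M$ on $Y(\overline K)$, defined up to a bounded function. This function is additive in $M$, compatible with pull-back by morphisms, and bounded below outside the base locus of $M$. If $M$ is ample and $Y$ and $M$ are defined over $K$, then $Y(K)$ has finitely many points of bounded height (Northcott's property). We write $h=h_L$.

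Our geometric constructions (graphs, normalisations, base loci, closures) commute with extension of algebraically closed fields. We may therefore carry them out once, over the algebraic closure of one field of definition. In particular, the closed sets $B$ and $E$ below do not change when $K$ is enlarged. Inequalities between heights are always meant for $\overline K$-points.

The first lemma uses the cone construction of Mumford \cite{Mu}.

\begin{lemma}[Cone Lemma]\label{cone}
Let $V\subset X$ be an irreducible subvariety of dimension $e\ge1$ which meets $U_m$. Let $\widetilde V$ be the normalised graph of $f^m|_V$, and $\delta=(L_m\cdot L_0^{e-1}\cdot\widetilde V)$. Then $\delta L_0-L_m$ has no base point on $\widetilde V$ above $V\cap U_m$. In particular,
$$
h(f^m(y))\le\delta\,h(y)+O(1)\,,\qquad\forall y\in V\cap U_m\,.
$$
\end{lemma}

\begin{proof}
Fix $y\in V\cap U_m$. Let $z_0,\dots,z_N$ be the sections of $L_m$ on $\widetilde V$ given by the coordinates, and let $z$ be one of them which does not vanish above $y$. Let $W$ be the normalisation of $V$. The push-forward $\Delta$ of $\operatorname{div}(z)$ to $W$ is an effective Weil divisor with $(\Delta\cdot L_0^{e-1})=\delta$, and its image in $\PP^N$ misses $y$.

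Let $\Delta'$ be a component of $\Delta$, with image $Y\subset\PP^N$. A general linear projection to $\PP^{e}$ maps $Y$ onto a hypersurface missing the image of $y$. Hence some form of degree at most $\deg Y\le(\Delta'\cdot L_0^{e-1})$ vanishes on $Y$ but not at $y$. Multiply these forms, with the multiplicities of $\Delta$, and complete the degree with a linear form not vanishing at $y$. We get a form $G$ of degree $\delta$ with $G(y)\neq0$ and $\operatorname{div}(G)\ge\Delta$ on $W$.

Consider the rational section $\sigma=G/z$ of $\delta L_0-L_m$. Each $\sigma z_i$ is a rational section of $\delta L_0$ with no pole in codimension one on the normal variety $W$. It is therefore regular on $W$, and so on $\widetilde V$. The $z_i$ have no common zero, so $\sigma$ is regular. It does not vanish above $y$.
\end{proof}

Set $D=\delta_1(1)+1$. Lemma~\ref{cone} with $V=X$ shows that $DL_0-L_1$ is effective, and hence so is its pull-back $DL_m-L_{m+1}$. Thus, for nef classes $M_1,\dots,M_{d-1}$,
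\begin{equation}\label{crude}
(L_{m+1}\cdot M_1\cdots M_{d-1})\le D\,(L_m\cdot M_1\cdots M_{d-1})\,.
\end{equation}
In particular $q_m\le D$. The same lemma allows us, after adding a constant to $h$, to assume until the end of \S\ref{boot} that
\begin{equation}\label{norm}
h\ge1\,,\qquad h\circ f\le D\,h\ \text{ on }U_1\,.
\end{equation}

The second lemma is a uniform form of the density theorem of \cite{BGT2}.

\begin{lemma}[Density Lemma]\label{dens}
Let $Z\subsetneq X$ be closed and $\eta>0$. There are a closed set $E\subsetneq X$ and a constant $C$ such that every $x\in X_f$ whose orbit is not eventually contained in $E$ satisfies
$$
\#\{0\le j<n: f^j(x)\in Z\}\le\eta n+C\,,\qquad\forall n\ge1\,.
$$
\end{lemma}

\begin{proof}
We use Noetherian induction on $Z$, for all $\eta$ at once. The empty set is trivial. If $Z$ is a union of two smaller closed sets, treat each with $\eta/2$. So let $Z$ be irreducible, and fix an integer $s\ge2/\eta$. For $1\le i\le s$, let $Z_i$ be the closure of $\{y\in Z\cap U_i: f^i(y)\in Z\}$.

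If $Z_i=Z$ for some $i$, then $f^i(Z\cap U_i)\subset Z$. An orbit which meets $Z$ then stays in $E=\bigcup_{0\le l<i}\overline{f^l(Z\cap U_i)}$ from that time on, and $\dim E<d$. The orbits under consideration therefore never meet $Z$.

Otherwise, apply the inductive hypothesis to $Z'=\bigcup_iZ_i\subsetneq Z$ with $\eta/2$. Each visit to $Z\setminus Z'$ is followed by $s$ steps outside $Z$, so there are at most $n/s+1$ such visits before time $n$.
\end{proof}

\section{Preparations}\label{prep}

\subsection{Predicting the Next Height}
We use Siu's inequality \cite[Theorem 2.2.15]{Laz}, which is valid in any characteristic \cite{Cu}: if $A$ and $A'$ are nef $\QQ$-Cartier divisors on a projective variety of dimension $d$ and $(A^d)>d\,(A^{d-1}\cdot A')$, then $A-A'$ is big.

The next lemma is a variant of the recursive inequalities of \cite{MW,X3}. Looking $m$ steps back but only one step ahead makes it asymptotically sharp. The ratio $q_m$ plays the part of the one-sided derivative of the pressure in \cite{BCD}.

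\begin{lemma}[Using Siu's Inequality]\label{siu}
Let $\ve>0$ be rational. For every large enough $m$, there is a closed set $B\subsetneq X$ such that
$$
\bigl|h(f^{m+1}(y))-q_m\,h(f^m(y))\bigr|\le\ve\,h(f^m(y))+\ve\,h(y)+O(1)
$$
for all $y\in U_{m+1}$ with $f^m(y)\notin B$.
\end{lemma}

\begin{proof}
Work on the normalised graph $\Gamma$ of $(f^m,f^{m+1})$. We claim that, for large $m$, the two divisors
\begin{equation}\label{big}
L_{m+1}+\ve L_0-(q_m-\ve)L_m\,,\qquad (q_m+\ve)L_m+\ve L_0-L_{m+1}
\end{equation}
are big. By \eqref{crude} and \eqref{degs}, every monomial $(L_{m+1}^i\cdot L_m^j\cdot L_0^{d-i-j})$ with $i+j\ge2$ is $o(\delta_1(m))$. Put $\kappa=\ve^{d-1}\delta_1(m)$, and recall that $q_m\le D$.

For $A=L_{m+1}+\ve L_0$, expanding the products gives
$$
(A^d)\ge d\,q_m\kappa\,,\qquad (A^{d-1}\cdot L_m)=(1+o(1))\kappa\,.
$$
For $A=(q_m+\ve)L_m+\ve L_0$, it gives
$$
(A^d)\ge d\,(q_m+\ve)\kappa\,,\qquad (A^{d-1}\cdot L_{m+1})=(q_m+o(1))\kappa\,.
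$$
Siu's inequality now proves the claim. (If $q_m\le\ve$, the first divisor is trivially big.)

Choose a nonzero section of a multiple of each divisor in \eqref{big}. Let $B$ be the image of their zero sets under the morphism $\Gamma\to X$ induced by $f^m$. Then $\dim B<d$. If $y\in U_{m+1}$ and $f^m(y)\notin B$, then neither section vanishes above $y$. The heights attached to the divisors \eqref{big} are bounded below at such points, and this is the required inequality.
\end{proof}

\subsection{First Key Lemma}
Applying Siu's inequality on a subvariety would create a new base locus inside it. Lemma~\ref{cone} creates none, which gives the following counterpart of the small singular pressure of \cite{BCD}.

\begin{lemma}[Small Singular Growth]\label{key1}
Let $Z\subsetneq X$ be closed. There is $s\ge1$ such that, for each $r\ge1$, there is $C_r$ with
\begin{equation}\label{ssg}
h(f^r(y))\le s\,\delta_2(r)\,h(y)+C_r\,,\qquad\forall y\in U_r\text{ with }f^r(y)\in Z\,.
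\end{equation}
Consequently, if $\Lambda>\lambda_2$, then for every large enough $r$ (independently of $K$) there is $T$ such that
\begin{equation}\label{avoid}
y\in U_r\,,\quad h(y)\ge T\,,\quad h(f^r(y))\ge\Lambda^rh(y)\quad\Longrightarrow\quad f^r(y)\notin Z\,.
\end{equation}
\end{lemma}

\begin{proof}
Choose a form $G$, of some degree $s\ge1$, which vanishes on $Z$ but not on $X$. Since $f$ is dominant, $G\circ f^r$ defines an effective Cartier divisor in $|sL_r|$ on the graph of $f^r$. Above $U_r$, this graph is isomorphic to $U_r$. Thus every $y$ as in \eqref{ssg} lies in the projection $V\subset X$ of one of the finitely many components of the divisor that meet the preimage of $U_r$. Such a $V$ has dimension $d-1$, and the corresponding component is the graph of $f^r|_V$. As $L_r$ and $L_0$ are nef,
$$
(L_r\cdot L_0^{d-2}\cdot\widetilde V)\le(L_r\cdot L_0^{d-2}\cdot sL_r)=s\,\delta_2(r)\,.
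$$
Lemma~\ref{cone}, applied to each $V$, gives \eqref{ssg}.

For \eqref{avoid}, take $r$ so large that $s\,\delta_2(r)+1<\Lambda^r$, and take $T=C_r$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{heights}}\label{boot}

For $x\in X_f$, write $x_n=f^n(x)$ and $h_n=h(x_n)$.

\subsection{Choosing the Pivot}
We fix the constants in the following order. Take $\Lambda\in(\lambda_2,\lambda_1)$, and a rational $\ve>0$ with $\Lambda+4\ve<\lambda_1$. By \eqref{degs}, there is $m\ge1$ with $q_m\ge\Lambda+4\ve$ to which Lemma~\ref{siu} applies. Let $B$ be the closed set given by that lemma. Choose $r\ge m$ large enough for \eqref{avoid} with $Z=B$. Then choose $\eta>0$ such that
\begin{equation}\label{eta}
\eta\,r\,(m+1)\log(2D^{m+1})\le\tfrac12\log2\,,
\end{equation}
and let $E$ be the closed set given by Lemma~\ref{dens} for $B$ and $\eta$. None of these choices depends on $K$.

Given $K$, Lemmas~\ref{siu} and~\ref{key1} provide $T\ge1$ such that, for every $x\in X_f(K)$,
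\begin{align}
\label{up}
n\ge m\,,\ \ x_n\notin B\,,\ \ h_n\ge T\,,\ \ h_{n-m}\le2h_n&\quad\Longrightarrow\quad h_{n+1}\ge\Lambda h_n\,,\\
\label{out}
h_n\ge T\,,\ \ h_{n+r}\ge\Lambda^rh_n&\quad\Longrightarrow\quad x_{n+r}\notin B\,.
\end{align}
For \eqref{up}, take $T$ so large that the bounded term in Lemma~\ref{siu} is at most $\ve T$. That lemma then gives $h_{n+1}\ge(q_m-4\ve)h_n$.

\begin{definition}[Pivot]
An integer $n_*\ge0$ is a \emph{pivot} for $x$ if $h_{n_*}\ge T$ and $h_{j+1}\ge\Lambda h_j$ for $n_*\le j<n_*+r$.
\end{definition}

The use of density zero to limit the damage done by visits to a base locus, in the next proof, is borrowed from \cite{X3}.

\begin{lemma}[Constructing the Pivot]\label{pivot}
There is $C$, depending on $K$, such that every $x\in X_f(K)$ whose orbit is infinite and not eventually contained in $E$ has a pivot $n_*\le C(1+\log h(x))$.
\end{lemma}

\begin{proof}
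Let $\cB$ be the set of $n$ such that $x_n\in B$ or $h_n<T$. The points $x_n$ are distinct and lie in $X(K)$. By Northcott's property and Lemma~\ref{dens},
\begin{equation}\label{few}
\#\bigl(\cB\cap[0,n)\bigr)\le\eta n+C_K\,,\qquad\forall n\ge1\,,
\end{equation}
with $C_K$ independent of $x$.

For $n\ge m$, put $H_n=\max_{n-m\le j\le n}h_j$, and call $n$ \emph{rising} if $H_n\le2h_n$. If $n$ is rising and $n\notin\cB$, then $h_{n+1}\ge\Lambda h_n$ by \eqref{up}, so that $n+1$ is rising too. Hence a rising time $n$ with $\cB\cap[n,n+r)=\emptyset$ is a pivot.

By \eqref{norm}, we always have $H_{n+1}\le DH_n$. If $n+1$ is not rising, then the maximum defining $H_{n+1}$ is attained before $n+1$. In that case $H_{n+1}\le H_n$ and $h_{n+1}<H_n/2$. It follows that
\begin{equation}\label{halve}
H_{n+m+1}\le H_n/2\quad\text{if none of }n+1,\dots,n+m+1\text{ is rising.}
\end{equation}

Suppose that there is no pivot up to time $n=m+\ell(m+1)$. Every rising time in $(m,n]$ then has an element of $\cB$ less than $r$ steps ahead. By \eqref{few}, there are at most $b=r(\eta(n+r)+C_K)$ such times. Cut $(m,n]$ into $\ell$ blocks of length $m+1$. A block without rising times divides $H$ by at least $2$, by \eqref{halve}. Each of the other blocks, of which there are at most $b$, multiplies $H$ by at most $D^{m+1}$. Since $H_m\le D^mh(x)$, we get from \eqref{eta} that
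$$
1\le H_n\le2^{-\ell}(2D^{m+1})^{b}D^mh(x)\le C'\,2^{-\ell/2}\,h(x)\,,
$$
with $C'$ independent of $x$ and $\ell$. This bounds $\ell$ by a multiple of $1+\log h(x)$.
\end{proof}

\subsection{Second Key Lemma}

\begin{lemma}[Bootstrap]\label{key2}
If $n_*$ is a pivot for $x\in X_f(K)$, then $h_{n+1}\ge\Lambda h_n$ for all $n\ge n_*$.
\end{lemma}

\begin{proof}
Set
$$
n_\infty=\sup\{n: h_{j+1}\ge\Lambda h_j\text{ for all }n_*\le j<n\}\ge n_*+r\,,
$$
and suppose that $n_\infty$ is finite. Then $h_{n_\infty-r}\ge T$ and $h_{n_\infty}\ge\Lambda^rh_{n_\infty-r}$, so $x_{n_\infty}\notin B$ by \eqref{out}. Since $r\ge m$ and $\Lambda>1$, we also have $h_{n_\infty-m}\le h_{n_\infty}$ and $h_{n_\infty}\ge T$. Thus \eqref{up} gives $h_{n_\infty+1}\ge\Lambda h_{n_\infty}$, contradicting the definition of $n_\infty$.
\end{proof}

\subsection{Conclusion of the Proofs}

\begin{proof}[Proof of Theorem~\ref{main} and of Theorem~\ref{heights}(a)]
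The implications (c)$\Rightarrow$(b)$\Rightarrow$(a) of Theorem~\ref{main} are clear. Let $x$ satisfy (a), and let $Z\subsetneq X$ be closed. For Theorem~\ref{main}, enlarge $K$ so that $x$ and $Z$ are defined over it.

Lemmas~\ref{pivot} and~\ref{key2} give $n_*\le C(1+\log h(x))$ such that $h_{n+1}\ge\Lambda h_n$ for $n\ge n_*$. Let $r_Z$ and $T_Z\ge1$ be constants for which \eqref{avoid} holds for $Z$. If $n\ge n_*+\log T_Z/\log\Lambda$, then $h_n\ge T_Z$ and $h_{n+r_Z}\ge\Lambda^{r_Z}h_n$. Therefore $x_{n+r_Z}\notin Z$. This proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{heights}(b) and (c)]
Let the orbit be dense. We have just seen that it is generic, and that $h_n$ eventually increases to infinity. Take any rational $\ve'>0$ and any large $m'$. By genericity, Lemma~\ref{siu} for $(\ve',m')$ applies to $y=x_{n-m'}$ for all large $n$. It gives
$$
\limsup_{n\to\infty}|h_{n+1}/h_n-q_{m'}|\le2\ve'\,.
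$$
As this holds for all large $m'$, \eqref{degs} shows that every limit point of $h_{n+1}/h_n$ is within $2\ve'$ of $\lambda_1$. This proves (b).

If the orbit lies in a closed set $Z\subsetneq X$, then \eqref{ssg} gives $h_{n+j}\le s\,\delta_2(j)h_n+C_j$ for all $n\ge0$ and $j\ge1$. Hence $\limsup h_n^{1/n}\le(s\,\delta_2(j))^{1/j}$, and (c) follows by letting $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{surf}]
Finite orbits are eventually periodic, and dense orbits are covered by Theorem~\ref{main}. In the remaining case, the orbit is infinite and its closure consists of finitely many irreducible curves $Y_i$ and finitely many points. For large $n$, the point $x_n$ lies on exactly one curve $Y_{i(n)}$. Each $Y_i$ contains infinitely many points of the orbit, so $f$ maps $Y_i\cap U_1$ densely into a single $Y_{i'}$. Thus $i(n+1)$ is a function of $i(n)$, and $i(n)$ is eventually periodic. Finally, a closed set either contains $Y_i$ or meets it in finitely many points.
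\end{proof}

\section{Proof of Theorem~\ref{canon}}\label{sec:canon}

Now $X=\PP^d$ and $\kk=\overline\QQ$. From here on, $h$ is the standard Weil height, defined with the maximum norm $\|\cdot\|_v$ at each place $v$. The height of a tuple of polynomials is that of its vector of coefficients. Sums over the places of a number field are weighted by the normalised local degrees. The letter $C$ denotes constants, at least $2$, which depend only on $f$ and may change from line to line.

Let $F_m$ be a tuple of coprime forms of degree $\delta_1(m)\le C^m$ representing $f^m$. It is obtained from the $m$-fold composite of $F_1$ by removing a common factor. Gelfond's inequality \cite[\S1.6]{BG} therefore gives $h(F_m)\le C^m$.

\subsection{Prediction Without a Base Locus}
We replace Siu's inequality by the Cauchy--Schwarz inequality on a line through the point. The exponent of the error is then the geometric mean of $\lambda_1$ and $\lambda_2$.

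We use the intersection pairing of adelic line bundles on $\PP^1$ \cite{Zh}. It is nonnegative on nef bundles. On integrable bundles of degree zero it is negative semidefinite, by the Hodge index theorem \cite{YZ}. The device of replacing a point by a small circle at each place is taken from Favre and Rivera-Letelier \cite{FRL}.

\begin{proposition}\label{effective}
For all $m\ge1$ and all $y\in U_{m+1}$,
$$
\bigl|h(f^{m+1}(y))-q_m\,h(f^m(y))\bigr|\le C\sqrt{\delta_1(m)\delta_2(m)}\;h(y)+C^m\,.
$$
\end{proposition}

\begin{proof}
\emph{Step 1: a line through $y$.}
Represent $y$ by a vector with one coordinate equal to $1$. For a second vector $w$, consider the tuples of binary forms
$$
P(t_0,t_1)=F_{m+1}(t_0y+t_1w)\,,\qquad Q(t_0,t_1)=F_m(t_0y+t_1w)\,.
$$
The base loci of $F_m$ and $F_{m+1}$ have codimension at least two and do not contain $y$. So, for general $w$, each of the tuples $P$ and $Q$ has no common zero on $\PP^1$. Taking resultants, we find a nonzero polynomial in $w$ of degree at most $C^m$ whose nonvanishing guarantees this. We may thus fix such a $w$ with integer entries in $[0,C^m]$. With $\mathsf h=h(y)+C^m$, we have
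\begin{equation}\label{hPQ}
h(P)+h(Q)\le C\delta_1(m)\,\mathsf h\,,\qquad h(P(0,1))+h(Q(0,1))\le C^m\,.
\end{equation}
Let $\overline A$ and $\overline B$ be the pull-backs of the standard adelic $\mathcal O(1)$ by $P$ and $Q$. They are nef, with potentials $g_v=\log\|P\|_v$ and $g'_v=\log\|Q\|_v$.

\smallskip
\emph{Step 2: a resultant of small height.}
For linear forms $\ell,\ell'$ on $\PP^d$, let $R(\ell,\ell')=\operatorname{Res}(\ell\circ P,\ell'\circ Q)$. This is a nonzero polynomial in the coefficients of $\ell$ and $\ell'$. We claim that
\begin{equation}\label{hR}
h(R)\le C\delta_2(m)\,\mathsf h\,.
\end{equation}
Regard $y$ and $w$ momentarily as variables, and write the resultant as
$$
\cR(\ell,\ell',y,w)=c(y,w)\,\cR_0(\ell,\ell',y,w)\,,
$$
where $c$ is the greatest common divisor of its coefficients as a polynomial in $(\ell,\ell')$. For general $(\ell,\ell')$, the polynomial $\cR$ is the Chow form of the codimension two cycle
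$$
\{\ell\circ F_{m+1}=0\}\cdot\{\ell'\circ F_m=0\}\,.
$$
A component of this cycle which lies in one of the two base loci is an irreducible component of that base locus. The part of the cycle formed by these components is thus independent of the general pair $(\ell,\ell')$, and its Chow form divides $c$. The other components come from a proper intersection on the graph of $(f^m,f^{m+1})$. By \eqref{crude}, their total degree is at most
$$
(L_{m+1}\cdot L_m\cdot L_0^{d-2})\le D\,\delta_2(m)\,.
$$
So $\cR_0$ has degree at most $D\delta_2(m)$ in each of $y$ and $w$. The Sylvester determinant and Gelfond's inequality give $h(\cR_0)\le C^m$. At our $(y,w)$, the polynomial $R$ is a nonzero scalar multiple of $\cR_0(\cdot,\cdot,y,w)$, and \eqref{hR} follows.

\smallskip
\emph{Step 3: the intersection number.}
We next check the standard bound
\begin{equation}\label{AB}
\overline A\cdot\overline B\le h(R)+Cm\,.
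\end{equation}
Let $\mu_v$ be the curvature measure of $\overline B$ at $v$. For a nonzero binary form $G(t)=\prod_i\det(a_i,t)$ of degree $\delta_1(m+1)$ over $\mathbb C_v$, put
$$
c_v=\sum_ig'_v(a_i)+\int(g_v-\log|G|_v)\,d\mu_v\,.
$$
By the Poincar\'e--Lelong formula, $c_v$ does not depend on $G$, and the induction formula for intersection numbers reads $\overline A\cdot\overline B=\sum_vc_v$. Take $G=\ell\circ P$, so that $R(\ell,\ell')=\pm\prod_i\ell'(Q(a_i))$.

At a finite place, $\mu_v$ has finite support. Choose $\ell$, and then $\ell'$, with integral coefficients and general reduction. Then the integral vanishes, and $c_v=\log|R(\ell,\ell')|_v\le\log\|R\|_v$.

At an infinite place, average over $\ell$ and $\ell'$ with coefficients on the unit circle. Jensen's formula gives $\int\log|\ell(z)|\,d\ell\ge\log\|z\|$ for every vector $z$. Hence $c_v\le\int\log|R|_v\,d\ell\,d\ell'\le\log\|R\|_v+Cm$. This proves \eqref{AB}.

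\smallskip
\emph{Step 4: Cauchy--Schwarz.}
The adelic $\QQ$-line bundle $\overline M=\overline A-q_m\overline B$ has degree zero. It is given by the functions $\vf_v=g_v-q_mg'_v$ of $t=t_1/t_0$. By nefness, \eqref{hR} and \eqref{AB},
\begin{equation}\label{M2}
-\overline M^2\le2q_m\,\overline A\cdot\overline B\le C\delta_2(m)\,\mathsf h\,.
\end{equation}

Let $\tau_v=1$ at finite places and $\tau_v=1/4$ at infinite places. Set
$$
\alpha_v=\tau_v\min\Bigl\{\frac{\|P(1,0)\|_v}{\|P\|_v},\frac{\|Q(1,0)\|_v}{\|Q\|_v}\Bigr\}\le1\,,
$$
where the denominators are norms of coefficient vectors. Define $\beta_v$ in the same way, with $(0,1)$ in place of $(1,0)$. Almost all of these numbers equal $1$. Let $\overline N$ be the degree zero bundle given by the functions
$$
\log\max(|t|_v,\alpha_v)-\log\max(|t|_v,1/\beta_v)\,.
$$
Its curvature at $v$ is $\sigma_{\alpha_v}-\sigma_{1/\beta_v}$. Here $\sigma_a$ is the uniform measure on $|t|=a$ at an infinite place, and the Dirac mass at the Gauss point of radius $a$ at a finite place. Since heights are nonnegative, \eqref{hPQ} gives
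\begin{equation}\label{N2}
-\overline N^2=\sum_v\log\frac1{\alpha_v\beta_v}\le2h(P)+2h(Q)+2\log4\le C\delta_1(m)\,\mathsf h\,.
\end{equation}

By the choice of $\alpha_v$, the constant terms of $P(1,t)$ and $Q(1,t)$ dominate on the support of $\sigma_{\alpha_v}$. Thus $\int\vf_v\,d\sigma_{\alpha_v}$ equals $\vf_v(0)$ at finite places, and differs from it by at most $(1+q_m)\log2$ at infinite places. The same holds for $\sigma_{1/\beta_v}$ and $\vf_v(\infty)$. Therefore
$$
\overline M\cdot\overline N=\sum_v\vf_v(0)-\sum_v\vf_v(\infty)+O(1)\,,
$$
with an error bounded in terms of $D$ only. The first sum is $h(f^{m+1}(y))-q_mh(f^m(y))$, and the second is at most $C^m$ in absolute value by \eqref{hPQ}. Finally, the Hodge index theorem together with \eqref{M2} and \eqref{N2} gives
$$
|\overline M\cdot\overline N|\le\bigl(\overline M^2\,\overline N^2\bigr)^{1/2}\le C\sqrt{\delta_1(m)\delta_2(m)}\;\mathsf h\,.\qedhere
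$$
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{canon}]
If the orbit of $x$ is not dense, then $\hat h(x)=0$ by Theorem~\ref{heights}(c). Assume that it is dense, so that $h_{n+1}/h_n\to\lambda_1$ by Theorem~\ref{heights}(b). Fix $\rho$ and $\Lambda'$ with $\sqrt{\lambda_1\lambda_2}<\rho<\Lambda'<\lambda_1$. Proposition~\ref{effective}, applied to $y=x_{n-m}$, gives a constant $C_1\ge2$ such that, for all large $n$,
\begin{equation}\label{last}
\Bigl|\frac{h_{n+1}}{h_n}-q_m\Bigr|\le C_1\rho^m\,\frac{h_{n-m}}{h_n}+\frac{C_1^m}{h_n}\,,\qquad 1\le m\le n\,.
\end{equation}
Letting $n\to\infty$ with $m$ fixed, we obtain $|\lambda_1-q_m|\le C_1(\rho/\lambda_1)^m$.

Now take $m=\lfloor\gamma n\rfloor$, where $\gamma\in(0,1/2)$ satisfies $C_1^\gamma\le\lambda_1^{1/2}$. For large $n$, we have $h_{n-m}/h_n\le(\Lambda')^{-m}$ and $h_n\ge\lambda_1^{3n/4}$. So \eqref{last} yields
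$$
\Bigl|\frac{h_{n+1}}{h_n}-\lambda_1\Bigr|\le2C_1(\rho/\Lambda')^{\lfloor\gamma n\rfloor}+\lambda_1^{-n/4}\,.
$$
The right-hand side is summable in $n$. Hence the product of the ratios $h_{n+1}/(\lambda_1h_n)$ over large $n$ converges to a finite nonzero limit, and so does $\lambda_1^{-n}h_n$.
\end{proof}

\end{document}
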